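\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\e}{e}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[$q$-multiplicative functions at polynomial values of primes]
{Mean values of $q$-multiplicative functions along polynomial values of primes}
\author{Claude}
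\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a polynomial of degree at least $2$ and let $q\ge2$ be any base.
We prove an asymptotic formula for $\sum_{n\le x}\Lambda(n)f(P(n))\e(\theta n)$
that holds uniformly for all $q$-multiplicative functions $f$, whose digit
weights may vary arbitrarily with the position. It gives a necessary and
sufficient condition for cancellation, and shows that the inner digits of
$P(p)$ behave like independent uniform digits in every product test. We also
determine the exact exponent in the theorem of Drmota and Rivat on squares of
primes, throughout the range of that theorem, and extend this to all degrees.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A bounded sequence $u(n)$ satisfies a \emph{Prime Number Theorem} if
$x^{-1}\sum_{n\le x}\Lambda(n)u(n)$ converges, and it is \emph{M\"obius
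disjoint} if $\sum_{n\le x}\mu(n)u(n)=o(x)$. For sequences defined by digits
such questions go back to Gelfond \cite{Ge}, who asked how the sum of digits
$s_q$ is distributed in residue classes along primes and along polynomials.
Mauduit and Rivat settled the primes \cite{MR10} and the squares \cite{MR09},
and Spiegelhofer \cite{Sp23} treated the Thue--Morse sequence along cubes.
Polynomials of any degree were handled in large prime bases by Drmota, Mauduit
and Rivat \cite{DMR}, and recently in all large bases by Drmota, M\"ullner and
Rivat \cite{DMuR}.

Drmota and Rivat \cite{DR} combined primes with a non-linear polynomial. To a
strongly $q$-multiplicative function $f$ they attach two constants
$c(f)\le\eta(f)$, recalled in Section~\ref{sec:results}. They prove that,
uniformly in $\theta$,
\begin{equation}\label{eq:DR}
  \sum_{n\le x}\Lambda(n)f(n^2)\e(\theta n)
  \ll(\log x)^{5/2}\,x^{1-\frac1{40}c(f)+\frac{16}5\eta(f)^2},
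\end{equation}
provided that $q$ is prime, $f$ is proper and $\eta(f)\le1/2000$.

We improve this theorem in two ways. First, we replace the upper bound by an
asymptotic formula that needs no hypothesis on the $q$-multiplicative function
(Theorem~\ref{th:main}). In particular the weight of a digit may depend on its
position. Second, we find the true exponent in \eqref{eq:DR}
(Theorem~\ref{th:exact}). The saving is $2\sigma(f)\ge2c(f)$, where $\sigma(f)$
is the rate of decay of the Fourier transform of $f$, and no larger saving is
possible.

Throughout, $q\ge2$ is an integer and $P$ is a polynomial of degree $d\ge2$
with $P(\N)\subseteq\N$. We write $\lambda=\lambda(x)$ for the least integer
such that $P(n)<q^\lambda$ for all $n\le x$, so that $q^\lambda\asymp x^d$.
One consequence of the asymptotic formula is a counterpart of Delange's mean
value theorem \cite{De}.

\begin{theorem}\label{th:criterion}
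For every $q$-multiplicative function $f$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\sum_{n\le x}\Lambda(n)f(P(n))\e(\theta n)=o(x)$ for every $\theta\in\R$.
\item[(b)] $\sum_{j\ge0}\sum_{0\le a<q}\abs{f(aq^j)-\e(\xi aq^j)}^2=\infty$
for every rational $\xi$.
\end{enumerate}
When they hold, {\rm(a)} is uniform in $\theta$.
\end{theorem}

Another concerns the joint distribution of the digits $\varepsilon_j(P(p))$.
Let $\psi(x)=\sum_{n\le x}\Lambda(n)$.

\begin{theorem}\label{th:indep}
There is $c=c(q,d)>0$ such that, uniformly for integers
$0\le\kappa\le\lambda/2$ and for all complex functions $w_j$ on
$\{0,\dots,q-1\}$ with $|w_j|\le1$,
\[
  \sum_{n\le x}\Lambda(n)\prod_{\kappa\le j<\lambda-\kappa}w_j\bigl(\varepsilon_j(P(n))\bigr)
  =\psi(x)\prod_{\kappa\le j<\lambda-\kappa}\Bigl(\frac1q\sum_{0\le a<q}w_j(a)\Bigr)
  +O\bigl(xq^{-c\kappa}\bigr).
\]
\end{theorem}

Bassily and K\'atai \cite{BK} proved such a statement for a bounded number of
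digits at distance at least $\lambda^{1/3}$ from both ends. Here all the inner
digits take part at once, and the error is $o(x)$ as soon as $\kappa\to\infty$.
Some outer digits must be omitted, as the congruence $p^2\equiv1\bmod8$ for odd
$p$ shows.

\subsection*{Proof strategy and plan of the paper}

We count the digit positions at which $f$ differs noticeably from an additive
character. If there are few, the Fourier transform of $f$ is concentrated and
the circle method applies. If there are many, we estimate sums of type II
(Section~\ref{sec:II}) and of type I (Section~\ref{sec:I}). A division of this
kind occurs in the work of Green \cite{Gr} and Bourgain \cite{Bo} on Walsh
functions.

In the second case we cut the expansion of $P(mn)$ into blocks and remove all
blocks but one by the Cauchy--Schwarz inequality. This idea comes from
\cite{MR09,MR10} and, in iterated form, from Spiegelhofer \cite{Sp20}. To make
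it work for a polynomial we shift $n$ by $h\sum_{a\in A}Q^at_a$, where $Q$ is a
power of $q$. Each unwanted block is independent of one of the variables $t_a$,
provided that certain digits of the Taylor coefficients vanish. For a set $A$
of the type studied by Haight \cite{Hai} and Ruzsa \cite{Ru}, these digits are
so few that they can be prescribed by the choice of $h$.

In Section~\ref{sec:proof} we run this dichotomy at every distance from the two
ends of the expansion. That produces an error term proportional to the Fourier
transform of the inner digits, which is what the exact exponent requires. The
tools are collected in Section~\ref{sec:prelim}.

\subsection*{Notation and basic definitions}

We write $\N=\{0,1,\dots\}$, $[N]=\Z\cap[1,N]$ and $\e(y)=\exp(2\pi iy)$. The
unit circle is $\U$, the distance from $y$ to $\Z$ is $\norm y$, and $\E$
denotes an average over a finite set. The $r$-fold sumset of $A$ is $rA$, with
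$0A=\{0\}$. The leading coefficient of $P$ is $\alpha$; note that $d!\,P$ has
integer coefficients. Implied constants may depend on $q$, $P$ and fixed
auxiliary parameters, but not on $f$ unless we say so. The letter $c$ denotes
positive constants, independent of $f$ and of the coefficients of $P$, which
may change from line to line. We always assume that $x$ is large.

\subsection*{$q$-multiplicative functions}

Let $m=\sum_j\varepsilon_j(m)q^j$ be the expansion of $m\in\N$ in base $q$. For
a set $I$ of indices put $m_I=\sum_{j\in I}\varepsilon_j(m)q^j$.

\begin{definition}
A function $f:\N\to\U$ is \emph{$q$-multiplicative} if $f(0)=1$ and
$f(m)=\prod_jf(\varepsilon_j(m)q^j)$. It is \emph{strongly} $q$-multiplicative
if also $f(qm)=f(m)$, and it is then \emph{proper} unless it is an additive
character. We call $f$ \emph{linear on $I$} if $f(m_I)=\e(\xi m_I)$ for some
real $\xi$ and all $m$.
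\end{definition}

\section{Statement of the results}\label{sec:results}

For a $q$-multiplicative function $f$ and a finite set $I$ of indices let
\[
  \wh f_I(\xi)=\prod_{j\in I}\frac1q\sum_{0\le a<q}f(aq^j)\e(-\xi aq^j).
\]
This is the mean of $f(m)\e(-\xi m)$ over the integers with $m=m_I$. Put
$I_\kappa=[\kappa,\lambda-\kappa)$, and let $\cF_\kappa$ be the set of rationals
in $[0,1)$ whose denominator is at most $q^\kappa$ and coprime to $q$. We keep
the outer digits and replace the inner ones by their rational Fourier
components:
\[
  f_{\kappa,\xi}(m)=f(m-m_{I_\kappa})\e(\xi m_{I_\kappa}),\qquad
  \Pi_\kappa f=\sum_{\xi\in\cF_\kappa}\wh f_{I_\kappa}(\xi)\,f_{\kappa,\xi}.
\]
The value $f_{\kappa,\xi}(P(n))$ depends only on a residue class of $n$ and on
its approximate size. For fixed $\kappa$ the main term below is therefore given
by the prime number theorem in arithmetic progressions.

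\begin{theorem}\label{th:main}
There is $\delta=\delta(q,d)\in(0,1/3]$ with the following property. Let
$\varpi$ be $\Lambda$ or $\mu$. Uniformly for all $q$-multiplicative $f$, all
real polynomials $R$ of degree less than $d$ and all integers
$0\le\kappa\le\lambda/10$,
\[
  \sum_{n\le x}\varpi(n)f(P(n))\e(R(n))
  =\sum_{n\le x}\varpi(n)\,\Pi_\kappa f(P(n))\e(R(n))+O\bigl(xE_\kappa(f)\bigr),
\]
where
\[
  E_\kappa(f)=\max_{\kappa\le K\le\lambda/2}q^{-\delta K}\|\wh f_{I_K}\|_\infty
  \le q^{-\delta\kappa}.
\]
In particular, with $\kappa=0$,
\begin{equation}\label{eq:upper}
  \sum_{n\le x}\varpi(n)f(P(n))\e(R(n))\ll xE_0(f).
\end{equation}
\end{theorem}

A term of degree $d$ in $R$ can be absorbed into $f$. For the M\"obius function
the main term is always small.

\begin{corollary}\label{cor:mobius}
For every $C>0$ we have $\sum_{n\le x}\mu(n)f(P(n))\ll_Cx(\log x)^{-C}$,
uniformly over all $q$-multiplicative $f$.
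\end{corollary}

Now let $f$ be strongly $q$-multiplicative. The constants in \eqref{eq:DR} are
\[
  c(f)=-\tfrac12\log_q\|\wh f_{[0,2)}\|_\infty,\qquad
  \eta(f)=\log_q\max_\xi\sum_{0\le u<q}\bigl|\wh f_{\{0\}}(\xi+u/q)\bigr|.
\]
The sequence $\|\wh f_{[0,\ell)}\|_\infty$ is submultiplicative. Hence there is
a number $\sigma(f)$ such that
\begin{equation}\label{eq:sigma}
  q^{-\sigma(f)\ell}\le\|\wh f_I\|_\infty\le q^{-\sigma(f)\ell+o(\ell)}
\end{equation}
for all intervals $I$ of length $\ell$. We have $\sigma(f)\ge c(f)$, which is
positive for proper $f$, and Parseval's identity gives
$\sigma(f)\le\eta(f)\le1/2$ (see \cite[Section~3]{DR}). Put
\[
  \Theta(f)=\limsup_{x\to\infty}\frac1{\log x}\,
  \log\sup_{\theta\in\R}\Bigl|\sum_{n\le x}\Lambda(n)f(P(n))\e(\theta n)\Bigr|.
\]

\begin{theorem}\label{th:exact}
Every strongly $q$-multiplicative $f$ satisfies
$\Theta(f)\le1-d\min(\sigma(f),\delta/2)$. If $\sigma(f)\le\delta/2$, or if
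$\eta(f)\le1/(d\,4^d)$, then
\[
  \Theta(f)=1-d\,\sigma(f).
\]
\end{theorem}

For $d=2$ the last condition is $\eta(f)\le1/32$, so every function covered by
\eqref{eq:DR} is included.

For $f=\e(\gamma s_q)$ the estimates of Mauduit and Rivat, recalled in
\cite[Section~2]{DR}, give $c(f)\gg\norm{(q-1)\gamma}^2/\log q$ with an absolute
constant, and $\eta(f)\to0$ uniformly in $\gamma$ as $q\to\infty$. So
Theorem~\ref{th:exact} determines $\Theta(f)$ for all real $\gamma$ and all
$q\ge q_0(d)$. Using its first assertion for the remaining bases, we obtain
\[
  \sum_{n\le x}\Lambda(n)\e\bigl(\gamma s_q(P(n))+\theta n\bigr)
  \ll_{\gamma}x^{1-c_d\norm{(q-1)\gamma}^2/\log q}
\]
for every $q\ge2$, where $c_d>0$ depends only on $d$.

\begin{remark}
Parseval's identity in $\theta$ shows that $\Theta(f)\ge1/2$. The formula
$\Theta(f)=1-d\sigma(f)$ therefore needs some restriction: it fails for the
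Thue--Morse sequence when $d\ge3$, since there $\sigma(f)=1-\log3/\log4$. Our
$\delta$ is very small, and for this sequence we obtain a power saving but not
the value of $\Theta(f)$.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

In this section $f$ is an arbitrary $q$-multiplicative function.

\subsection{Fourier transforms of $q$-multiplicative functions}

If $z_0=1$ and $z_1,\dots,z_{q-1}\in\U$, then
$1-|\E_az_a|^2=\frac12\E_{a,a'}|z_a-z_{a'}|^2\asymp\sum_a|z_a-1|^2$. Thus
\begin{equation}\label{eq:variance}
  1-\bigl|\wh f_{\{j\}}(\xi)\bigr|^2\asymp\sum_{0\le a<q}\abs{f(aq^j)-\e(\xi aq^j)}^2.
\end{equation}
For the constant function $1$ a geometric series gives
\begin{equation}\label{eq:geom}
  \bigl|\wh1_{[a,b)}(\xi)\bigr|\le\min\bigl(1,\,q^{a-b}\norm{q^a\xi}^{-1}\bigr).
\end{equation}
Distinct $\xi,\xi'\in\cF_\kappa$ satisfy $\norm{q^a(\xi-\xi')}\ge q^{-2\kappa}$
for all $a\ge0$. In particular
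\begin{equation}\label{eq:orth}
  \bigl|\wh1_{I_\kappa}(\xi-\xi')\bigr|\le q^{4\kappa-\lambda}.
\end{equation}

\begin{lemma}\label{le:sieve}
If $I\subseteq I_\kappa$ and $I_\kappa\setminus I$ contains two disjoint
intervals of length $2\kappa$, then
$\sum_{\xi\in\cF_\kappa}|\wh f_{I_\kappa}(\xi)|\le2\|\wh f_I\|_\infty$.
\end{lemma}

\begin{proof}
For either interval $I'$, the spacing just noted and the large sieve
\cite[Theorem~7.7]{IK} give $\sum_{\xi\in\cF_\kappa}|\wh f_{I'}(\xi)|^2\le2$.
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{definition}
An index $j$ is \emph{$\epsilon$-irregular} for $f$ if
$|f((a+1)q^j)-f(aq^j)f(q^j)|\ge\epsilon$ for some $0\le a<q$.
\end{definition}

This property involves only the weights at the positions $j$ and $j+1$. It is
unchanged when $f$ is multiplied by an additive character.

\begin{lemma}\label{le:sup}
If an interval $I$ contains $n$ indices that are $\epsilon$-irregular, then
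$\|\wh f_I\|_\infty\ll q^{-cn}$, where $c=c(q,\epsilon)>0$.
\end{lemma}

\begin{proof}
If $j$ is irregular, one of the numbers $f(aq^i)\e(-\xi aq^i)$ with $a<q$ and
$i\in\{j,j+1\}$ is at distance at least $\epsilon/3$ from $1$. Apply
\eqref{eq:variance}.
\end{proof}

\subsection{$L^p$ estimates}

For real $p\ge1$ let
\[
  \cN_p(f,[a,b))=\sup_\xi\Bigl(\sum_{0\le u<q^{b-a}}\bigl|\wh f_{[a,b)}(\xi+uq^{-b})\bigr|^p\Bigr)^{1/p}.
\]
For $a\le b\le b'$ we have
\begin{equation}\label{eq:submult}
  \cN_p(f,[a,b'))\le\cN_p(f,[a,b))\,\cN_p(f,[b,b')).
\end{equation}
To see this, write $uq^{-b'}=u_1q^{-b'}+u_2q^{-b}$ and sum over $u_2$ first,
noting that $\wh f_{[b,b')}$ has period $q^{-b}$. If $f$ is linear on an
interval $I$, then \eqref{eq:geom} gives $\cN_1(f,I)\ll1+|I|$, and
$\cN_p(f,I)\le C_p$ for $p>1$.

\begin{lemma}\label{le:Lp}
Given $p>1$ and $\zeta>0$, there is $\epsilon=\epsilon(q,p,\zeta)>0$ with the
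following property. If $f$ is linear on $I_K$ and at most $5\epsilon K$ indices
$j<\lambda$ are $\epsilon$-irregular, then $\cN_p(f,[0,\lambda))\ll q^{\zeta K}$.
\end{lemma}

\begin{proof}
Cut $[0,\lambda)\setminus I_K$ into at most $2K/\ell+2$ intervals of length at
most $\ell$. On each of them $\cN_p\le q^\ell$. Suppose that one of them,
$[a,b)$, contains no irregular index. Then
$|f(uq^j)-f(q^j)^u|\le(u-1)\epsilon$ for $1\le u\le q$ and $a\le j<b$. By
induction $|f(q^{a+i})-f(q^a)^{q^i}|\le(q^i-1)\epsilon$, and hence
\[
  |f(yq^a)-f(q^a)^y|\le y\epsilon\qquad(0\le y<q^{b-a}).
\]
It follows that $\cN_p(f,[a,b))\le C_p+q^{2\ell}\epsilon$. For
$\epsilon\le q^{-2\ell}$, \eqref{eq:submult} now gives the bound
$(C_p+1)^{2K/\ell+3}q^{5\epsilon\ell K}$. Choose $\ell$ large and then
$\epsilon$ small.
\end{proof}

\subsection{Correlations in several variables}

The next lemma is a Gowers norm estimate. Bounds of this type are due to
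Konieczny \cite{Ko} and to Fan and Konieczny \cite{FK}. We prove the form that
we need.

\begin{lemma}\label{le:gowers}
Let $k\ge2$, and suppose that at least $\epsilon\tau$ indices $j<\tau$ are
$\epsilon$-irregular for $f$. Let $\chi_1,\dots,\chi_k$ be functions of
$t\in[0,q^\tau)^k$ such that $|\chi_i|\le1$ and $\chi_i$ does not depend on
$t_i$. Then, for every $y\in\N$,
\[
  \E_t\,f(y+t_1+\dots+t_k)\prod_i\chi_i(t)\ll q^{-c\tau},\qquad c=c(q,k,\epsilon)>0.
\]
\end{lemma}

\begin{proof}
The range of $y+t_1$ meets at most two intervals $[uq^\tau,(u+1)q^\tau)$. By
translating $t_1$ and including an indicator function in $\chi_2$, we may assume
that $q^\tau\mid y$. After $k$ applications of the Cauchy--Schwarz inequality,
the $2^k$-th power of the modulus of the average is at most $\E\,\Gamma$, where
\[
  \Gamma=\prod_{\omega\in\{0,1\}^k}
  f\bigl(y+t_1^{\omega_1}+\dots+t_k^{\omega_k}\bigr)^{(-1)^{|\omega|}}
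\]
and the $2k$ numbers $t_i^0,t_i^1$ are independent and uniform in $[0,q^\tau)$.

We may assume $\tau$ large and choose $\gg\tau$ irregular indices $j$ whose
intervals $(j-2k,j+k]$ are disjoint and lie in $[0,\tau)$. Call $(j-k,j]$ the
core of $j$. Call $j$ isolated if all $2k$ numbers have only zero digits in
$(j-2k,j-k]$ and in $(j,j+k]$. These events are independent and have
probability $q^{-4k^2}$.

Fix all digits outside the cores. When $k$ numbers are added, no carry crosses
$k$ zero digits. Hence $\Gamma=\Gamma'\prod_{j\text{ isolated}}\Gamma_j$, where
$\Gamma_j$ is formed like $\Gamma$ from the digits in the core of $j$, with
$y=0$, and $\Gamma'$ does not involve the isolated cores. It suffices to show
that $\Gamma_j$ takes two values at distance at least $\epsilon$. For then
$|\E\,\Gamma_j|\le1-c$, and each chosen index contributes a factor
$1-cq^{-4k^2}$ to the bound for $\E\,\Gamma$.

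Take all $t_i^1=0$, and let the $t_i^0$ be positive multiples of $q^{j-k+1}$
with sum $q^j$. Then add $aq^j$ to both $t_1^0$ and $t_1^1$. For $\omega\ne0$
the original sum is less than $q^j$, so the value of $f$ is multiplied by
$f(aq^j)$. For $\omega=0$ it changes from $f(q^j)$ to $f((a+1)q^j)$. Thus
$\Gamma_j$ is multiplied by $f((a+1)q^j)/(f(aq^j)f(q^j))$. For a suitable digit
$a$ this is at distance at least $\epsilon$ from $1$.
\end{proof}

\subsection{Sums and differences}

Haight \cite{Hai} constructed sets of residues whose difference set is the whole
group while a given multiple sumset is small. The following lemma is contained
in Ruzsa's version of this result \cite{Ru}. We include a short proof based on
lattice simplices, a standard source of sets with many differences \cite{HRY}.

\begin{lemma}\label{le:cover}
For every $\zeta>0$ there are an integer $D$, a set of integers
$A\subseteq[0,D)$ and a $D$-periodic set $J\subseteq\Z$ such that $J+A=\Z$ and
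$J^*=\bigcup_{0\le r<d}(J-rA)$ has density at most $\zeta$. Necessarily
$|A|\ge1/\zeta$.
\end{lemma}

\begin{proof}
In $\Z^k$ let $A=\{-e_1,\dots,-e_k\}$ and
$\Sigma_r=\{y\in\N^k:\sum y_i=k+r\}$. Then $\Sigma_0-rA=\Sigma_r$ and
$|\Sigma_r|=\binom{2k+r-1}{k-1}\le2^r|\Sigma_0|$. The points $y-e_i$ with
$y\in\Sigma_0$ and $y_i=0$ are distinct, so
\[
  |\Sigma_0+A|\ge k\binom{2k-2}{k-2}\ge\frac k3|\Sigma_0|.
\]
Map $\Z^k$ to some $\Z/D\Z$ by a homomorphism that is injective on $\Sigma_0+A$.
On average, $\lceil dD\log k/|\Sigma_0+A|\rceil$ random translates of
$\Sigma_0+A$ miss at most $Dk^{-d}$ residues. Fix such translates. Let $J$
consist of the corresponding translates of $\Sigma_0$, together with one point
for each missed residue, chosen so that $J+A=\Z/D\Z$. For $r<d$ we get
$|J-rA|\ll_dD(\log k)/k+Dk^{r-d}$. Take $k$ large.
\end{proof}

We use the lemma on two scales, so as to leave long gaps at prescribed places.

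\begin{lemma}\label{le:design}
Let $0<\beta\le1/d$. There are integers $B$ and $G$ with $1/\beta\le G\le\beta B$,
and a set $A\subseteq[0,\beta B]$ of more than $d$ integers, with the following
property. Let $\mathcal C$ be a union of two intervals of at most $2B$ integers
each. Let $\mathcal E$ be a set of at most $2d$ real numbers of modulus at least
$(d+2)\beta B$. Then there are a set $Z\subseteq\Z$ and elements $a(j)\in A$,
for $j\in\mathcal C\setminus\{0\}$, such that
\begin{enumerate}
\item[(i)] $a(j)-j\notin A$;
\item[(ii)] $Z$ contains $j-a(j)-(r-1)A$ and $-rA$ for $1\le r\le d$;
\item[(iii)] $|Z|\le\beta G$, and $Z$ is at distance at least $G$ from $\mathcal E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $(D_1,A_1,J_1)$ from Lemma~\ref{le:cover} with $\zeta=1/(10d)$, and put
$B_1=\lceil D_1/\beta\rceil$. Take $(D_2,A_2,J_2)$ with $\zeta=\beta/(12B_1)$.
Let $G$ be a large multiple of $D_2$, and put
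\[
  B=GB_1,\qquad A=\{Ga_1+a_2:\ a_1\in A_1,\ a_2\in A_2\}.
\]
At most $8d$ integers are at distance less than $2$ from $\mathcal E/G$. We can
therefore translate $J_1$ so that $J_1^*$ contains none of them.

For $j\notin A-A$ choose $a(j)=Ga_1+a_2$ with $\lfloor j/G\rfloor-a_1\in J_1$
and $j-a_2\in J_2$. Then (i) holds. The points of $j-a(j)-(r-1)A$ lie in
$J_2^*\cap(\mathcal C-[0,B])$, a set with at most
$6B\beta/(12B_1)=\beta G/2$ elements. They also lie within $G$ of
$\{Gi:i\in J_1^*\}$, hence at distance at least $G$ from $\mathcal E$.

For $j\in A-A$ choose $a(j)=\min A$ if $j>0$ and $a(j)=\max A$ if $j<0$. Again
(i) holds. These $j$ and the sets $-rA$ require at most $2d(D_1D_2)^{d+2}$
points in (ii), which is at most $\beta G/2$ for large $G$. All these points
have modulus at most $(d+1)\beta B$, so (iii) follows.
\end{proof}

\subsection{Exponential sums}

We quote three estimates. The first is Weyl's inequality in several variables,
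in the contrapositive form of \cite[Lemma~2.1]{TZ}.

\begin{lemma}\label{le:weyl}
Let $\phi$ be a real polynomial in $n_1,\dots,n_k$, and let $\vartheta$ be the
coefficient of a non-constant monomial $\prod n_l^{i_l}$. Let
$N_1,\dots,N_k\ge H\ge1$, and suppose that
$\norm{r\vartheta}\ge H\prod N_l^{-i_l}$ for all $r\in[H]$. Then
$\E_{n_l\in[N_l]}\e(\phi)\ll H^{-c}$, with constants depending only on $k$ and
$\deg\phi$. The hypothesis on $\vartheta$ holds in particular if
$H\prod N_l^{-i_l}\le|\vartheta|\le1/(2H)$.
\end{lemma}

The second is the theorem of Davenport and Hua (see \cite[Theorem~1.1]{GT}).
For $M\ge2$ and every $C>0$, uniformly in real polynomials $\phi$ of degree at
most $d$ and arithmetic progressions $\mathcal P\subseteq[M]$,
\begin{equation}\label{eq:davenport}
  \sum_{m\in\mathcal P}\mu(m)\e(\phi(m))\ll_CM(\log M)^{-C}.
\end{equation}
The third is Harman's bound \cite[Theorem~1]{Har}. If $\phi$ has degree $d$ and
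its leading coefficient is at distance less than $r^{-2}$ from a reduced
fraction with denominator $r$, then
\begin{equation}\label{eq:harman}
  \sum_{n\le x}\Lambda(n)\e(\phi(n))\ll x^{1+o(1)}\bigl(r^{-1}+x^{-1/2}+rx^{-d}\bigr)^\rho,
  \qquad\rho=4^{1-d}.
\end{equation}

\subsection{Combinatorial identity}

From now on $1\le M\le2x^{2/3}$ and $N=2x/M\ge x^{1/3}$. For $F:\N\to\U$ put
\[
  S_{I}=\E_{m\in[M]}\max_{\mathcal J}\Bigl|\sum_{n\in\mathcal J}F(mn)\Bigr|,\qquad
  S_{II}=\E_{m,m'\in[M]}\max_{\mathcal J}\Bigl|\sum_{n\in\mathcal J}F(mn)\overline{F(m'n)}\Bigr|,
\]
where $\mathcal J$ runs over the intervals in $[N]$. We need a version of
Vaughan's method that loses no power of $\log x$.

\begin{lemma}\label{le:vaughan}
Let $2\le H\le x$. Suppose that $S_I\ll N/H$ for all $M$, and that
$S_{II}\ll N/H$ for $M\ge x^{1/3}$. Suppose also that $[x]$ is a disjoint union
of $O(H^{C_0})$ progressions on each of which $F=\e(\phi)$ for a polynomial
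$\phi$ of degree at most $d$. Then
$\sum_{n\le x}\varpi(n)F(n)\ll_{C_0}xH^{-1/4}$ for $\varpi\in\{\Lambda,\mu\}$.
\end{lemma}

\begin{proof}
Vaughan's identities \cite[Section~13.4]{IK} with both parameters $x^{1/3}$,
followed by the Cauchy--Schwarz inequality, give the bound
$x(\log x)^4H^{-1/2}$. This suffices if $H\ge(\log x)^{16}$.

Otherwise the case $\varpi=\mu$ follows from \eqref{eq:davenport}. For
$\varpi=\Lambda$ the sum equals $-\sum_{mn\le x}\mu(m)(\log m)F(mn)$. Put
$M_0=\exp(H^{1/32})\le\exp(\sqrt{\log x})$. By the bound for $S_I$, the terms
with $m\le M_0$ contribute $\ll x(\log M_0)^2/H$. On a dyadic range
$m\asymp M'\ge M_0$ we fix $n$ and apply \eqref{eq:davenport} on each
progression, with partial summation. The range contributes
$\ll xH^{C_0}(\log M')^{1-C}$. The sum over these ranges is
$\ll xH^{C_0}(\log M_0)^{2-C}$, which is admissible for large $C$.
\end{proof}

The last hypothesis will be checked by the following observation.
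\begin{equation}\label{eq:progressions}
\begin{minipage}{0.84\linewidth}
If $f$ is linear on $I_K$, then $[x]$ splits into $O(q^{2K})$ progressions on
each of which $f(P(n))$ is a constant multiple of $\e(\xi P(n))$.
\end{minipage}
\end{equation}
Indeed, the lowest $K$ digits of $P(n)$ have period $d!\,q^K$, and
$\lfloor P(n)/q^{\lambda-K}\rfloor$ is constant on each of $O(q^K)$ intervals.

For $\deg R<d$ and $\xi\in q^{-\lambda}\Z/\Z$ let
\[
  W(\xi)=\frac1x\sum_{n\le x}\varpi(n)\e(\xi P(n)+R(n)).
\]
Let $\fM(H)$ be the set of those $\xi$ for which $\norm{r\xi}\le Hq^{-\lambda}$
for some $r\in[H]$. It has $O(H^2)$ elements. By Dirichlet's theorem it contains
every $\xi$ once $H\ge q^{\lambda/2}$.

\begin{lemma}\label{le:minor}
There is $c_1=c_1(d)\in(0,1)$ such that $W(\xi)\ll H^{-c_1}$ whenever $H\ge1$
and $\xi\notin\fM(H)$.
\end{lemma}

\begin{proof}
We may assume that $H$ is large. Put $H_1=H^{1/(8d)}\ll x^{1/16}$ and
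$F=\e(\xi P+R)$. If $\phi$ is the phase in $S_I$ or $S_{II}$, then
\[
  \Bigl|\sum_{n\in\mathcal J}\e(\phi(n))\Bigr|
  \le\sum_{n\in[N]}\bigl|\E_{u\in[N/H_1]}\e(\phi(n+u))\bigr|+\frac{2N}{H_1}.
\]
The Cauchy--Schwarz inequality leads to a Weyl sum in which $m^du^d$ has the
coefficient $\alpha\xi$. If $M<H_1$, which occurs only for $S_I$, we fix $m$ and
use the coefficient $m^d\alpha\xi$ of $u^d$. In both cases Lemma~\ref{le:weyl}
applies with parameter $H_1$. Otherwise we would have
$\norm{r\xi}\ll H_1^{2d+1}q^{-\lambda}$ for some positive integer
$r\ll H_1^{d+1}$, contrary to $\xi\notin\fM(H)$. Lemma~\ref{le:vaughan}
completes the proof.
\end{proof}

\section{Sums of type II}\label{sec:II}

In this section and the next, $\epsilon>0$ is fixed and $1\le K\le\lambda$. The
function $g$ is $q$-multiplicative, depends only on the digits in
\[
  \mathcal I=[0,K)\cup[\lambda-K,\lambda),
\]
and has at least $\epsilon K$ indices that are $\epsilon$-irregular. We take
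$F(n)=g(P(n))\e(R(n))$, where $R$ may now have any degree up to $d$.

\begin{proposition}\label{pr:II}
For $M\ge x^{1/3}$ we have $S_{II}\ll Nq^{-cK}$, where $c=c(q,d,\epsilon)>0$.
\end{proposition}

\subsection{Choosing the parameters}

Let $\beta$ be small in terms of $d$ and $\epsilon$, and take $A,B,G$ from
Lemma~\ref{le:design}. These are constants, and we may assume that $K$ is large.
Put
\[
  \tau=\Bigl\lceil\frac K{(d+2)B}\Bigr\rceil,\quad w=(d+2)\tau,\quad
  T=q^\tau,\quad Q=q^w=T^{d+2},\quad V=Q^G.
\]
Then $K\le Bw\le2K$, and
\[
  Q\le V^\beta,\qquad V\le q^{2\beta K},\qquad
  Q^a\le q^{2\beta K}\ \ (a\in A),\qquad q^{6\beta K}\le x^{1/3}.
\]
Let $s_1=\lfloor\log_qN-6\beta K\rfloor\ge0$. For $s\in\{0,s_1\}$ and
$1\le r\le d$ define $L_r(s)$ by
\[
  q^{L_r(s)}=M^dN^{d-r}(q^sV)^r.
\]
Since $d\ge2$ we have $s_1<L_1(0)$. Also $L_1(s_1)\ge\lambda-6\beta K$.

Discard the irregular indices within $(2d+4)\beta K$ of any of the $4d$ numbers
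$rs$ and $L_r(s)$. At least $\epsilon K/2$ remain, and each of them lies in one
of the two intervals $(s,L_1(s))$. All irregular indices belong to
$\mathcal I\cup\{\lambda-K-1\}$, which is covered by at most $3K/\tau$ intervals
of length $\tau$. So there is a remaining index $b$ such that
\begin{equation}\label{eq:live}
  [b,b+\tau)\ \text{contains at least $\epsilon\tau/6$ irregular indices.}
\end{equation}
Fix $s\in\{0,s_1\}$ with $s<b<L_1(s)$, and write $L_r=L_r(s)$.

We divide the digits into the blocks $C_j=[b+jw,\,b+(j+1)w)\cap\N$, for
$j\in\Z$, and put $Q_j=q^{b+jw}$. Let $\mathcal C$ be the set of $j$ for which
$C_j$ meets $\mathcal I$; it contains $0$. Apply Lemma~\ref{le:design} to
$\mathcal C$ and
\[
  \mathcal E=\{(rs-b)/w,\ (L_r-b)/w:\ 1\le r\le d\}.
\]
This gives $Z$ and the elements $a(j)$. Let
$Z_r=\{j\in Z:q^{rs}<Q_j<q^{L_r}\}$. By part (iii) of the lemma,
\begin{equation}\label{eq:gap}
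\begin{aligned}
  &q^{rs}V\le Q_j\le q^{L_r}/V&&\text{for }j\in Z_r,\\
  &Q_j\le q^{rs}/V\ \text{ or }\ Q_j\ge q^{L_r}V&&\text{for }j\in Z\setminus Z_r.
\end{aligned}
\end{equation}

\subsection{Detection of digits of the Taylor coefficients}

For $v\in[V]$ and integer vectors $t=(t_a)\in[0,T)^A$ put
\[
  h=d!\,q^sv,\qquad z=\sum_{a\in A}Q^at_a.
\]
Our choices give $0\le hz\ll NTq^{-2\beta K}\le N/T$. By Taylor's formula,
\[
  P(m(n+hz))=P(mn)+\sum_{r=1}^dU_rz^r,\qquad U_r=\frac{P^{(r)}(mn)}{r!}(mh)^r.
\]
Define $U_r'$ in the same way with $m'$ in place of $m$. Put
\[
  Y=\sum_{a\in A}Q_{-a},\qquad U_1^*=U_1-Y,\qquad U_r^*=U_r\quad(r\ge2).
\]
Since $s<b-aw<L_1$ for $a\in A$, the numbers $U_r^*$ and $U_r'$ are integer
multiples of $q^{rs}$. They are $O(q^{L_r})$ for $m,m'\in[M]$ and $n\in[N]$.

With $\Delta(y)=\max(0,1-Q^2\norm y)$ we define the weight
\[
  \Psi(n,v)=\prod_{r=1}^d\prod_{j\in Z_r}
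  \Delta\Bigl(\frac{U_r^*}{Q_{j+1}}\Bigr)\Delta\Bigl(\frac{U_r'}{Q_{j+1}}\Bigr)
  \qquad(n\in\Z),
\]
which also depends on $m$ and $m'$. If $n\in[N]$ and $\Psi(n,v)\ne0$, then
\begin{equation}\label{eq:small}
  \norm{U_r^*/Q_{j+1}}\le Q^{-2},\quad\norm{U_r'/Q_{j+1}}\le Q^{-2}
  \qquad(1\le r\le d,\ j\in Z).
\end{equation}
For $j\in Z_r$ this is clear. For the other $j\in Z$ the quotients are integers
or are $O(1/V)$, by \eqref{eq:gap}.

The next lemma says that the weighted shifts cover almost all integers evenly.

\begin{lemma}\label{le:weight}
There is $\varrho>0$, independent of $m$, $m'$ and $t$, such that for every $t$
\[
  \E_{m,m'\in[M]}\,\E_{n\in[2N]}\bigl|\E_{v\in[V]}\Psi(n-hz,v)-\varrho\bigr|\ll\varrho/T.
\]
\end{lemma}

\begin{proof}
The Fourier coefficients of $\Delta$ are non-negative and have sum $1$. The
constant one is $Q^{-2}$, and the $l$-th is $O(Q^2/l^2)$. Hence $\Psi$ is a
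convex combination of the functions
\begin{equation}\label{eq:character}
  \e\Bigl(\sum_r\bigl(\xi_rU_r^*+\xi_r'U_r'\bigr)\Bigr),\qquad
  \xi_r=\sum_{j\in Z_r}\frac{l_{r,j}}{Q_{j+1}},\quad
  \xi_r'=\sum_{j\in Z_r}\frac{l'_{r,j}}{Q_{j+1}}.
\end{equation}
Let $\varrho$ be the total weight of the terms in which all the real numbers
$\xi_r,\xi_r'$ vanish. Then $\varrho\ge Q^{-4d|Z|}\ge V^{-4d\beta}$. The terms in
which some $|l_{r,j}|$ or $|l'_{r,j}|$ exceeds $V^{1/4}$ have total weight
$\ll Q^2V^{-1/4}\le V^{-1/8}$.

Consider any other term. Suppose that some $\xi_r\ne0$; the case of $\xi_r'$ is
the same. Take the least such $r$. By \eqref{eq:gap},
\[
  V^{1/2}q^{-L_r}\le|\xi_r|\ll V^{-3/4}q^{-rs}.
\]
Replace $n$ by $n-hz$ in \eqref{eq:character}. The phase becomes a polynomial of
degree at most $2d$ in $m,m',n,v$. Every $U_i$ with $i>r$ is divisible by
$v^{r+1}$, and no $U_i'$ involves $m$. So the coefficient of $m^dn^{d-r}v^r$ is
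$\vartheta=\binom dr\alpha(d!\,q^s)^r\xi_r$, and
\begin{equation}\label{eq:theta}
  \frac{V^{1/2}}{M^dN^{d-r}V^r}\ll|\vartheta|\ll V^{-3/4}.
\end{equation}
The mean square over $m,m',n$ of the average over $v$ is a Weyl sum in five
variables which still has this coefficient. Lemma~\ref{le:weyl} with
$H=V^{1/(4d)}$ bounds it by $O(V^{-2c_0})$, where $0<c_0\le1/8$ depends only on
$d$.

The expression in the lemma is therefore $O(V^{-c_0})$. If
$\beta\le c_0/(4d+1)$, this is $O(\varrho/T)$.
\end{proof}

\subsection{Carry properties}

Let $\mathcal B=\mathcal B(m,m')$ be the set of $n\in[2N]$ such that
$\norm{P(mn)/Q_j}\le1/T$ or $\norm{P(m'n)/Q_j}\le1/T$ for some $j\in\mathcal C$
with $Q_j\ge T$.

\begin{lemma}\label{le:carry}
We have $\E_{m,m'}|\mathcal B|\ll NT^{-c}$.
\end{lemma}

\begin{proof}
If $\norm y\le1/T$, then $|\E_{u\in[T/10]}\e(uy)|\ge1/2$. It therefore suffices
to bound $\E_{m,n}|\E_u\e(uP(mn)/Q_j)|^2$ for each of the $O(1)$ values of $j$.
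In this Weyl sum the coefficient of $um^dn^d$ is $\alpha/Q_j$. As
$T\le Q_j<q^\lambda$, we have $x^{-d}\ll\alpha/Q_j\ll1/T$. Apply
Lemma~\ref{le:weyl} with $H=T^{1/(4d)}$.
\end{proof}

Let $g_0(u)=g((q^bu)_{C_0})$. This function is $q$-multiplicative. By
\eqref{eq:live} it satisfies the hypothesis of Lemma~\ref{le:gowers}, with
$\epsilon/6$ in place of $\epsilon$. Write $X(n)=F(mn)\overline{F(m'n)}$.

\begin{lemma}\label{le:structure}
Let $n\in[N]$ and $\Psi(n,v)\ne0$. There are $y\in\N$ and functions $\chi_a(t)$
of modulus $1$, with $\chi_a$ independent of $t_a$, such that
\begin{equation}\label{eq:structure}
  X(n+hz)=g_0\Bigl(y+\sum_{a\in A}t_a\Bigr)\prod_{a\in A}\chi_a(t)
\end{equation}
for all $t$ with $n+hz\notin\mathcal B$.
\end{lemma}

\begin{proof}
Let $u=P(m(n+hz))$, so that $g(u)=\prod_{j\in\mathcal C}g(u_{C_j})$. We first
claim that, for $\tilde u\in\N$ and $j\in\mathcal C$,
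\begin{equation}\label{eq:same}
  \norm{(u-\tilde u)/Q_{j+1}}\ll T^{-2}Q^{-1}
  \quad\text{implies}\quad u_{C_j}=\tilde u_{C_j}.
\end{equation}
If $Q_j\ge T$, then $u/Q_j$ and $\tilde u/Q_j$ differ by $O(T^{-2})$ modulo $Q$.
Since $\norm{u/Q_j}>1/T$, their integer parts agree modulo $Q$. If $Q_j<T$, the
integer $u-\tilde u$ is within $O(1/T)$ of a multiple of the integer $Q_{j+1}$,
so it is such a multiple. This proves the claim.

Let $j\ne0$ and $a=a(j)$. Put $\tilde z=z-Q^at_a$ and
$\tilde u=P(m(n+h\tilde z))$. Then
\[
  u-\tilde u=YQ^at_a+\sum_rU_r^*(z^r-\tilde z^r).
\]
The number $z^r-\tilde z^r$ is a sum of $O(1)$ terms $lQ^i$, with integers
$0\le l<T^d$ and $i\in a+(r-1)A$. Since $j-i\in Z$, \eqref{eq:small} gives
\[
  \norm{U_r^*lQ^i/Q_{j+1}}\le l\norm{U_r^*/Q_{j-i+1}}\le T^dQ^{-2}=T^{-2}Q^{-1}.
\]
Moreover $YQ^at_a/Q_{j+1}=t_a\sum_{a'\in A}Q^{a-a'-j-1}$. No exponent here equals
$-1$, because $a-j\notin A$. So this number is within $O(TQ^{-2})$ of an integer.
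By \eqref{eq:same} we have $g(u_{C_j})=g(\tilde u_{C_j})$, and the right side
does not depend on $t_a$.

For $j=0$ put $\tilde u=P(mn)+q^b\sum_at_a$. The terms $U_r^*z^r$ are handled as
before, since $-rA\subseteq Z$. The remaining term satisfies
\[
  Yz/Q_1=\sum_{a,a'\in A}t_aQ^{a-a'-1}\equiv Q^{-1}\sum_at_a+O(TQ^{-2})\pmod1.
\]
Thus \eqref{eq:same} gives $g(u_{C_0})=g_0(y+\sum_at_a)$ with
$y=\lfloor P(mn)/q^b\rfloor$.

For $m'$ the same argument applies with $0$ in place of $Y$, and the block $C_0$
then contributes a constant. Finally, $R(m(n+hz))-R(m'(n+hz))$ is a polynomial
in $t$ of degree at most $d<|A|$, so each of its monomials omits a variable.
Collecting the factors gives \eqref{eq:structure}.
\end{proof}

\subsection{Upper bound for $S_{II}$}

For each pair $m,m'$ fix an interval $\mathcal J$ attaining the maximum in
$S_{II}$. Write $\approx$ for equality up to an error whose modulus has mean
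$O(\varrho NT^{-c})$ over $m,m'$. By Lemma~\ref{le:weight},
\[
  \varrho\sum_{n\in\mathcal J}X(n)\approx
  \E_t\E_v\sum_{n:\ n+hz\in\mathcal J}\Psi(n,v)X(n+hz).
\]
Let $\tilde X_{n,v}(t)$ be the right side of \eqref{eq:structure}. We replace the
condition $n+hz\in\mathcal J$ by $n\in\mathcal J$, and $X(n+hz)$ by
$\tilde X_{n,v}(t)$. This affects only terms for which $n+hz\in[2N]$ lies in
$\mathcal B$ or within $O(N/T)$ of an endpoint of $\mathcal J$. By
Lemmas~\ref{le:weight} and~\ref{le:carry} their total weight is $\approx0$.
Therefore
\[
  \varrho\sum_{n\in\mathcal J}X(n)\approx
  \E_v\sum_{n\in\mathcal J}\Psi(n,v)\,\E_t\tilde X_{n,v}(t).
\]
The inner average is $O(T^{-c})$ by Lemma~\ref{le:gowers}. By
Lemma~\ref{le:weight} with $t=0$, the quantity
$\E_v\sum_{n\in\mathcal J}\Psi(n,v)$ has mean $O(\varrho N)$. Dividing by
$\varrho$ gives $S_{II}\ll NT^{-c}$. Since $\tau\ge K/((d+2)B)$, this proves
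Proposition~\ref{pr:II}. \qed

\section{Sums of type I}\label{sec:I}

\begin{proposition}\label{pr:I}
For all $1\le M\le2x^{2/3}$ we have $S_I\ll Nq^{-cK}$, where $c=c(q,d,\epsilon)>0$.
\end{proposition}

\begin{proof}
Repeat Section~\ref{sec:II} with $X(n)=F(mn)$, omitting every factor and
condition that involves $m'$. The lower bound for $M$ was used only in the two
applications of Lemma~\ref{le:weyl}, which require $M\ge H$.

If $M<V^{1/(4d)}$ in Lemma~\ref{le:weight}, we fix $m$. The coefficient of
$n^{d-r}v^r$ is then $m^d\vartheta$, and \eqref{eq:theta} gives
\[
  \frac{V^{1/4}}{N^{d-r}V^r}\ll|m^d\vartheta|\ll V^{-1/2}.
\]
If $M<T^{1/(4d)}$ in Lemma~\ref{le:carry}, we again fix $m$. The coefficient of
$un^d$ then satisfies $T^{-1/4}N^{-d}\ll m^d\alpha/Q_j\ll T^{-3/4}$. In both
cases Lemma~\ref{le:weyl} applies to the remaining variables with the same $H$
as before.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

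Fix $\varpi\in\{\Lambda,\mu\}$ and $R$ of degree less than $d$. For any function
$\varphi$ on $[0,q^\lambda)$, with normalized discrete Fourier transform
$\wh\varphi$, put
\begin{equation}\label{eq:S}
  S(\varphi)=\frac1x\sum_{n\le x}\varpi(n)\varphi(P(n))\e(R(n))
  =\sum_{\xi\in q^{-\lambda}\Z/\Z}\wh\varphi(\xi)W(\xi).
\end{equation}

\begin{proposition}\label{pr:irregular}
Let $1\le K\le\lambda$. If $f$ is $q$-multiplicative and linear on $I_K$, and at
least $\epsilon K$ indices $j<\lambda$ are $\epsilon$-irregular, then
$S(f)\ll q^{-cK}$ with $c=c(q,d,\epsilon)>0$.
\end{proposition}

\begin{proof}
For $m<q^\lambda$ we have $f(m)=g(m)\e(\xi m)$, where
$g(m)=f(m_{\mathcal I})\e(-\xi m_{\mathcal I})$ and $\xi$ is a frequency of $f$
on $I_K$. Below $\lambda$, the irregular indices of $f$ and $g$ agree with $O(1)$
exceptions. Apply Propositions~\ref{pr:II} and~\ref{pr:I} with $\epsilon/2$ and
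$R+\xi P$, then Lemma~\ref{le:vaughan} and \eqref{eq:progressions}.
\end{proof}

\begin{proposition}\label{pr:step}
There is $c_2=c_2(q,d)\in(0,1)$ with the following property. Let
$0\le\kappa\le\lambda/10$ and $\kappa\le K\le\min(\lambda,10\kappa+10)$. If $f$
is $q$-multiplicative and linear on $I_K$, then
$S(f-\Pi_\kappa f)\ll q^{-c_2\kappa}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{le:sieve} the coefficients of $\Pi_\kappa f$ have total modulus at
most $2$, so we may assume that $\kappa$ is large. Each $f_{\kappa,\xi}$ is
linear on $I_K$. Its irregular indices are, with $O(1)$ exceptions, those of $f$
outside $I_\kappa$.

Let $p>1$ be the exponent conjugate to $6/c_1$, and let $H=2^{\kappa/4}$.
Lemma~\ref{le:minor} and the bound for the size of the sets $\fM(2^i)$ give
$\sum_\xi|W(\xi)|^{3/c_1}\ll1$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
  S(\varphi)\ll H^2\max_{\xi\in\fM(H)}|\wh\varphi(\xi)|
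  +H^{-c_1/2}\Bigl(\sum_\xi|\wh\varphi(\xi)|^p\Bigr)^{1/p}.
\end{equation}
Choose $\zeta=\zeta(q,d)>0$ with $q^{\zeta K}\le H^{c_1/4}$, and take $\epsilon$
from Lemma~\ref{le:Lp}.

\emph{Case 1: at most $4\epsilon K$ indices $j<\lambda$ are $\epsilon$-irregular
for $f$.} Take $\varphi=f-\Pi_\kappa f$. Lemma~\ref{le:Lp} applies to $f$ and to
every $f_{\kappa,\xi}$, so the last term of \eqref{eq:holder} is
$O(H^{-c_1/4})$.

Let $\xi\in\fM(H)$, so that $\xi=a/r+O(Hq^{-\lambda})$ with $r\le H$. The part of
$r$ composed of primes dividing $q$ divides $q^\kappa$. The integers
$m_{I_\kappa}$ are multiples of $q^\kappa$ below $q^{\lambda-\kappa}$. Hence
there is $\xi_1\in\cF_\kappa$ with
$\e(\xi m_{I_\kappa})=\e(\xi_1m_{I_\kappa})+O(Hq^{-\kappa})$ for all $m$. Using
\eqref{eq:orth} we obtain
\[
  |\wh\varphi(\xi)|\le
  \Bigl|\wh f_{I_\kappa}(\xi_1)-\sum_{\xi'\in\cF_\kappa}
  \wh f_{I_\kappa}(\xi')\,\wh1_{I_\kappa}(\xi_1-\xi')\Bigr|+O(Hq^{-\kappa})
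  \ll Hq^{-\kappa}.
\]
So the first term of \eqref{eq:holder} is $\ll H^3q^{-\kappa}\le q^{-\kappa/4}$.

\emph{Case 2: more than $4\epsilon K$ such indices are irregular.} Then
$S(f)\ll q^{-cK}$ by Proposition~\ref{pr:irregular}. If at least $2\epsilon K$
of them lie outside $I_\kappa$, that proposition also bounds every
$S(f_{\kappa,\xi})$. Otherwise cut $I_\kappa$ into two intervals of length at
least $4\kappa$. One of them, $I$, contains at least $\epsilon K$ irregular
indices. Lemmas~\ref{le:sieve} and~\ref{le:sup} then give
$\sum_{\xi\in\cF_\kappa}|\wh f_{I_\kappa}(\xi)|\le2\|\wh f_I\|_\infty\ll q^{-cK}$.
In either event $S(\Pi_\kappa f)\ll q^{-cK}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $\delta=c_2/5$ and $\kappa_0=\lfloor\lambda/10\rfloor$. The term
$K=\lfloor\lambda/2\rfloor$ shows that $E_\kappa(f)\gg q^{-\delta\lambda/2}$.
Every $f$ is linear on the empty set $I_\lambda$, so Proposition~\ref{pr:step}
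with $K=\lambda$ gives
\[
  S(f-\Pi_{\kappa_0}f)\ll q^{-c_2\lambda/10}\ll E_\kappa(f).
\]
Now let $\kappa\le\nu<\kappa_0$ and $\xi\in\cF_{\nu+1}$. The same proposition,
with $K=\nu+1$, allows us to replace $f_{\nu+1,\xi}$ by
\[
  \Pi_\nu f_{\nu+1,\xi}=\sum_{\xi'\in\cF_\nu}
  \wh f_{I_\nu\setminus I_{\nu+1}}(\xi')\,\wh1_{I_{\nu+1}}(\xi'-\xi)\,f_{\nu,\xi'}
\]
with an error $O(q^{-c_2\nu})$ in $S$. Multiply by $\wh f_{I_{\nu+1}}(\xi)$ and
sum over $\xi$. The terms with $\xi=\xi'$ add up to $\Pi_\nu f$. By
\eqref{eq:orth} and $|\cF_\nu|\le q^{2\nu}$, the others contribute
$O(q^{6\nu-\lambda})$. Lemma~\ref{le:sieve} with $I=I_{3\nu+3}$ therefore gives
\[
  S(\Pi_{\nu+1}f-\Pi_\nu f)\ll q^{-c_2\nu}\|\wh f_{I_{3\nu+3}}\|_\infty+q^{6\nu-\lambda}
  \ll q^{-2\delta\nu}E_\kappa(f)+q^{6\nu-\lambda}.
\]
The sum over $\nu$ is $\ll E_\kappa(f)+q^{-2\lambda/5}\ll E_\kappa(f)$. Finally,
$\Pi_0f$ is the constant $\wh f_{I_0}(0)$ on $[0,q^\lambda)$, which gives
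\eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mobius}]
Choose $\kappa$ with $q^{\delta\kappa}\asymp(\log x)^C$. Estimate the main term
of Theorem~\ref{th:main} by Lemma~\ref{le:sieve}, \eqref{eq:progressions} and
\eqref{eq:davenport}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:indep}]
Both sides are affine in each value $w_j(a)$. We may therefore assume that
$|w_j|=1$, and then that $w_j(0)=1$. The product is now a $q$-multiplicative
function $g$ depending only on the digits in $I_\kappa$. Put
$\kappa'=\lfloor\kappa/6\rfloor$. For non-zero $\xi\in\cF_{\kappa'}$,
\eqref{eq:geom} on $[\kappa',\kappa)$ gives
$|\wh g_{I_{\kappa'}}(\xi)|\le q^{2\kappa'-\kappa}\|\wh g_{I_\kappa}\|_\infty$.
These $\xi$ contribute at most
$q^{-\kappa/3}\|\wh g_{I_\kappa}\|_\infty\le E_{\kappa'}(g)$ to
$\Pi_{\kappa'}g$. Theorem~\ref{th:main} thus yields
\begin{equation}\label{eq:inner}
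  \sum_{n\le x}\Lambda(n)g(P(n))=\psi(x)\,\wh g_{I_\kappa}(0)+O\bigl(xE_{\kappa'}(g)\bigr).
\end{equation}
The theorem follows with $c=\delta/6$.
\end{proof}

Our lower bounds come from applying \eqref{eq:inner} to
\begin{equation}\label{eq:g}
  g(m)=f(m_{I_\kappa})\e(-\xi_0m_{I_\kappa}),\qquad
  \wh g_{I_\kappa}(0)=\wh f_{I_\kappa}(\xi_0),
\end{equation}
where $\xi_0$ is a rational with denominator $r$. The quotient $g(m)/f(m)$
depends only on the outer digits of $m$ and on $m\bmod r$. So $[x]$ splits into
$O(q^\kappa)$ intervals on each of which $g(P(n))/f(P(n))$ has period
$d!\,rq^\kappa$. Expanding this quotient in additive characters gives
\begin{equation}\label{eq:transfer}
  \sum_{n\le x}\Lambda(n)g(P(n))\ll rq^{2\kappa}\max_{y\le x}\
  \max_{d!\,rq^\kappa\theta\in\Z}\Bigl|\sum_{n\le y}\Lambda(n)f(P(n))\e(\theta n)\Bigr|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
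Assume (b) and fix $\kappa$. By \eqref{eq:variance}, each of the finitely many
coefficients of $\Pi_\kappa f$ tends to $0$ as $x\to\infty$. By
Theorem~\ref{th:main} the sum in (a) is $o(x)+O(xq^{-\delta\kappa})$, uniformly
in $\theta$. Let $\kappa\to\infty$.

Conversely, suppose that the series in (b) converges at a rational $\xi_0$. For
a large fixed $\kappa$, \eqref{eq:variance} gives
$|\wh f_{I_\kappa}(\xi_0)|\ge1/2$ for all $x$. By \eqref{eq:inner} the left side
of \eqref{eq:transfer} is then $\gg x$ in modulus. If (a) held, the right side
would be $o(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exact}]
Write $\sigma=\sigma(f)$ and $\eta=\eta(f)$. In this proof implied constants may
depend on $f$. The first assertion follows from \eqref{eq:upper} and
\eqref{eq:sigma}, since $\delta K+\sigma(\lambda-2K)$ is linear in $K$.

\emph{The lower bound when $\sigma\le\delta/2$.} Fix a large integer $u$, and
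then a much larger integer $\ell$. Up to one term of size $q^{-\ell}$, the
function $\wh f_{[0,\ell)}$ is a trigonometric polynomial with $q^\ell-1$
consecutive frequencies. By interpolation with the Dirichlet kernel, the maximum
of such a polynomial is $O(\ell)$ times its maximum at the points
$a/(q^\ell-1)$. As $\sigma\le1/2$, one of these points $\xi_0$ satisfies
$|\wh f_{[0,\ell)}(\xi_0)|\gg q^{-\sigma\ell}/\ell$.

Let $x\to\infty$ through values with $u\ell\mid\lambda$. Put $\kappa=\lambda/u$
and define $g$ by \eqref{eq:g}. Since $q^\ell\xi_0\equiv\xi_0\bmod1$ and $\ell$
is large in terms of $u$,
\[
  |\wh g_{I_\kappa}(0)|=|\wh f_{[0,\ell)}(\xi_0)|^{(\lambda-2\kappa)/\ell}
  \ge q^{-\sigma(\lambda-2\kappa)-\delta\kappa/12}.
\]
On the other hand
$\|\wh g_{I_K}\|_\infty\le\|\wh f_{I_{\max(K,\kappa)}}\|_\infty$. Using
\eqref{eq:sigma} and $2\sigma\le\delta$ we get
\[
  E_{\kappa'}(g)\le q^{-\sigma(\lambda-2\kappa)-\delta\kappa/6+o(\lambda)}.
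\]
So the main term dominates in \eqref{eq:inner}, and the maximum in
\eqref{eq:transfer} is $\gg_\ell xq^{-\sigma\lambda-3\kappa}$. Hence
$\Theta(f)\ge1-d\sigma-3d/u$. Let $u\to\infty$.

\emph{The case $\eta\le1/(d\,4^d)=\rho/(4d)$.} Put $\delta_1=\rho/(2d)$, so that
$\sigma\le\eta\le\delta_1/2$. Let $E^1$ be defined like $E$, with $\delta_1$ in
place of $\delta$. It suffices to prove \eqref{eq:upper} for $f$ and
$\varpi=\Lambda$, and \eqref{eq:inner} for the function $g$ just used, with
$x^{o(1)}E^1$ in place of $E$. The preceding arguments then apply with
$\delta_1$. We use \eqref{eq:S} directly, following the method of Maynard
\cite{May}; see also \cite{DMuR}.

Let $\varphi$ be $f$ or $g$, and put $\kappa'=0$ when $\varphi=f$. By
\eqref{eq:submult} we have $\cN_1(\varphi,I)\ll\lambda^2q^{\eta|I|}$ for every
interval $I\subseteq[0,\lambda)$. Let $K\le\lambda/(2d)$. If
$\xi\notin\fM(q^K)$, Dirichlet's theorem with parameter $d!\,q^{\lambda-K}$
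gives an approximation to $\alpha\xi$ whose denominator $r$ satisfies
$q^K\ll r\ll q^{\lambda-K}$. So \eqref{eq:harman} yields
\begin{equation}\label{eq:Wsharp}
  W(\xi)\ll x^{o(1)}q^{-\rho K}\qquad(\xi\notin\fM(q^K)).
\end{equation}

The set $\fM(q^K)$ is covered by arcs of radius $q^{K-\lambda}\le q^{-2K}$ whose
centres are $q^{-2K}$-spaced. On each arc, the sum of
$|\wh\varphi_{[\lambda-K,\lambda)}|$ over the multiples of $q^{-\lambda}$ is at
most $3\cN_1(\varphi,[\lambda-K,\lambda))$. The Sobolev--Gallagher inequality and
Bernstein's inequality in $L^1$ give
\[
  \sum_{\text{arcs}}\max_{\text{arc}}|\wh\varphi_{[0,2K)}|
  \ll\int_0^1\bigl(q^{2K}|\wh\varphi_{[0,2K)}|+|\wh\varphi_{[0,2K)}^{\,\prime}|\bigr)
  \ll\cN_1(\varphi,[0,2K)).
\]
Consequently
\[
  \sum_{\xi\in\fM(q^K)}|\wh\varphi(\xi)|\ll x^{o(1)}q^{3\eta K}\|\wh\varphi_{I_{2K}}\|_\infty.
\]
Combining this with \eqref{eq:Wsharp}, the frequencies outside $\fM(q^{\kappa'})$
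contribute to \eqref{eq:S} at most
\[
  x^{o(1)}\Bigl(\max_{\kappa'\le K\le\lambda/(2d)}q^{-(\rho-3\eta)K}\|\wh\varphi_{I_{2K}}\|_\infty
  +q^{(\eta-\rho/(2d))\lambda}\Bigr)\ll x^{o(1)}E^1_{\kappa'}(\varphi).
\]
Here we used $\rho-3\eta\ge2\delta_1$ and $\rho/(2d)-\eta\ge\delta_1/2$.

For $\varphi=f$ the $O(1)$ points of $\fM(1)$ contribute $O(E_0^1(f))$, as
required. For $\varphi=g$ and $R=0$, the point $\xi=0$ gives the main term of
\eqref{eq:inner}. Any other $\xi\in\fM(q^{\kappa'})$ satisfies
$0<\norm\xi\le q^{\kappa'-\lambda}$ or $\norm\xi\gg q^{-\kappa'}$. In the first
case $\wh1_{[\lambda-\kappa,\lambda)}(\xi)=0$, and in the second
$\wh1_{[0,\kappa)}(\xi)\ll q^{\kappa'-\kappa}$. These points therefore contribute
$\ll q^{3\kappa'-\kappa}\|\wh g_{I_\kappa}\|_\infty\le E^1_{\kappa'}(g)$. This
completes the proof.
\end{proof}

\end{document}
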